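# A large sieve for projective space and Serre's question on thin sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a thin subset of $\mathbb P^{n-1}(K)$, for any number field $K$, has $O(B^{n-1}(\log B)^\gamma)$ points of height at most $B$. This answers Serre's question in full; it was open for covers of degree two and three. The main tool is a large sieve for projective space which saves a factor $B^{1-\varepsilon}$, where the classical large sieve saves $B^{1/2}$. It also gives a short proof of the uniform dimension growth conjecture in every degree.

## 1. Introduction

Let $K$ be a number field and $n\ge2$. For $M\subset\mathbb P^{n-1}(K)$, let $N(M,B)$ count the points of $M$ whose multiplicative height relative to $K$ is at most $B$. The whole space has $\asymp B^n$ such points.

A set is *thin* if it is contained in a finite union of sets of two types:

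- Type I: the $K$-points of a proper closed subvariety.
- Type II: $\pi(Y(K))$, where $Y$ is geometrically integral and $\pi:Y\to\mathbb P^{n-1}$ is dominant and generically finite of degree $d\ge2$.

Using the large sieve, Cohen [Co] and Serre [Se, Ch. 13] proved $N(M,B)\ll B^{n-1/2}(\log B)^\gamma$ for thin $M$. Serre asked whether the exponent can be lowered to $n-1$ [Se, p. 178].

**Theorem 1.** *For every thin set $M\subset\mathbb P^{n-1}(K)$ there is a constant $\gamma$ such that*
$$N(M,B)\ll_M B^{n-1}(\log B)^\gamma\qquad(B\ge2).$$

For example, if $F\in\mathbb Z[x_1,\dots,x_n]$ is a form of even degree which is not a square, then $F(x)$ is a square for only $O(B^{n-1}(\log B)^{\gamma})$ integer vectors with $|x|\le B$. The exponent $n-1$ is optimal. Some logarithm is necessary, as the cover $y^2=x_1x_2+x_3^2$ shows.

### Previous results

The best general result is due to Buggenhout, Cluckers, Salberger, Santens and Vermeulen [BCSSV]. They use the determinant method, as developed by Heath-Brown [HB3], Salberger [Sa], Walsh [W] and others. They prove Serre's bound for covers of degree $d\ge4$. For $d=2,3$ they obtain
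$$B^{\,n-2+2/\sqrt d}(\log B)^{O(1)},$$
which exceeds the predicted exponent by $0.414\ldots$ and $0.154\ldots$ respectively.

More was known in special cases. Serre settled $n=2$ [Se, §9.7]. Broberg treated $n=3$, $d\ge3$, up to a factor $B^\varepsilon$ [Br]. Heath-Brown and Pierce treated smooth cyclic covers with $n\ge10$ [HP]. Under nondegeneracy hypotheses, Bonolis, Pierce and Woo obtained an excess in the exponent that tends to zero with the dimension [BPW1]. The question was open even for double covers of the plane. See [BPW2] for a survey.

### The sieve

Up to $B^\varepsilon$, Serre's bound holds for arbitrary sifted sets. Write $\mathrm Np$ for the norm of a prime ideal $p$ and $\mathbb F_p$ for its residue field.

**Theorem 2.** *Fix integers $1\le s\le n-1$ and $r\ge1$, and constants $c,C>0$. Let $B\ge2$, and let $P$ be the power of two with $P\le B^{1/r}<2P$. Let $\mathcal P$ be a set of at least $cP/\log 2P$ primes of $K$ with $P\le \mathrm Np<2P$. For each $p\in\mathcal P$, let $A_p\subset\mathbb P^{n-1}(\mathbb F_p)$ satisfy*
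$$\#A_p\le(1-c)\,\#\mathbb P^{n-1}(\mathbb F_p),\qquad \#(A_p\cap\Pi)\le C\,\mathrm Np^{\,s-1}\ \text{ for every hyperplane }\Pi .$$
*Then the number of points of $\mathbb P^{n-1}(K)$ of height at most $B$ that reduce into $A_p$ for all $p\in\mathcal P$ is*
$$\ll_{K,n,r,c,C}B^{\,s+(n+1)/r}.$$

For $s=n-1$ the hyperplane condition holds automatically with $C=2$. Thus any subset of $\mathbb P^{n-1}(K)$ that omits a fixed positive proportion of the residue classes, for a positive proportion of the primes, has $O(B^{n-1+\varepsilon})$ points of height at most $B$. For $\mathbb P^1(\mathbb Q)$, a bound of this strength comes from Young's large sieve for rationals [Y].

**Corollary 3.** *Let $X\subset\mathbb P^N_K$ be an integral closed subvariety of dimension $m\ge1$ and degree $d\ge2$. Then:*

(a) $N(X(K),B)\ll_X B^m(\log B)^{\gamma}$ *for some* $\gamma=\gamma(X)$;

(b) $N(X(K),B)\ll_{K,N,d,\varepsilon}B^{m+\varepsilon}$.

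Part (a) follows at once from Theorem 1. Indeed, a finite linear projection $X\to\mathbb P^m$ has degree $d$, increases heights by at most a constant factor, and maps $X(K)$ to a thin set. For $d\ge4$, part (a) was known [CCDN, BCK]. For $d=3$ it removes the factor $B^\varepsilon$ from Salberger's theorem [Sa].

Part (b) is the uniform dimension growth conjecture. It was proved for $d\ne3$ in [HB3, BHS, Sa] (see [PaS] for number fields), and $d=3$ is the subject of the recent preprint [D3]. Here only the proof is new. It treats all degrees at once and does not use the determinant method.

### The idea

We estimate the mean square of $\sum_{q\sim Q}f_q(x)$ over $|x|\le B$, where $f_q=\prod_{p\mid q}f_p$ and $f_p$ is a mean-zero function on $\mathbb P^{n-1}(\mathbb F_p)$. This starting point is that of Heath-Brown's square sieve [HB1].

Because $f_p$ is invariant under scaling, Poisson summation returns a mean square of the same form, with $\widehat f_p$ in place of $f_p$ and with length $Q^2/B$. At the critical point $Q=B$ this alone gains nothing. We therefore take $q$ to be a product of many primes, and alternate Poisson summation with the removal of one prime by a trivial estimate. If $\|f_p\|_\infty\|\widehat f_p\|_\infty\ll \mathrm Np^{(n-2)/2}$, the shortening of the dual sums pays for these trivial estimates, and the process continues until no primes remain.

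The recursive use of Poisson summation and positivity is inspired by [HB2] and [Y]. Moduli with two factors were used for this problem, in a different way, in [HP].

Section 3 proves the mean value estimate. Section 4 deduces Theorem 2 and Corollary 3(b). Sections 5–7 prove Theorem 1.

## 2. Notation

Let $k=[K:\mathbb Q]$, let $\mathcal O$ be the ring of integers and $\mathfrak d$ the different. For $x\in(K\otimes\mathbb R)^n$ put $\|x\|=\max_{\sigma,i}|\sigma x_i|^k$, where $\sigma$ runs over the embeddings of $K$. We use the following standard facts, for $B\geq1$.

- A nonzero $x\in\mathcal O^n$ has $\|x\|\ge1$.
- A subvariety of $\mathbb A^n$ of dimension $j$ and bounded degree contains $O(B^j)$ vectors $x\in\mathcal O^n$ with $\|x\|\le B$.
- A projective point of height $H$ has a representative $x\in\mathcal O^n$ with $\|x\|\ll H$. It has $O(B/H)$ representatives with $\|x\|\le B$, and none if $H>B$.

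Fix a positive integer $D$ with $D\mathfrak d^{-1}\subset\mathcal O$, and an integral ideal $\mathfrak c$ from a fixed set of ideal class representatives. Call a prime $p\nmid D\mathfrak c$ *usable* if $p\mathfrak c$ is principal. By the unit theorem, $p\mathfrak c$ then has a generator $\varpi_p$ with $|\sigma\varpi_p|^k\asymp \mathrm Np$ for all $\sigma$. Over $\mathbb Q$, take $D=1$, $\mathfrak c=\mathbb Z$ and $\varpi_p=p$.

Let $\langle p\rangle$ be the largest power of two not exceeding $\mathrm Np$. Quantities indexed by primes, such as $\langle p\rangle$, $\varpi_p$ and $f_p$, are extended multiplicatively to squarefree ideals. Functions on $\mathbb F_p^n$ are also viewed as functions on $\mathcal O^n$.

A function $\varphi:\mathbb F_p^n\to\mathbb C$ is *homogeneous* if $\varphi(tx)=\varphi(x)$ for all $t\in\mathbb F_p^\times$. Its Fourier transform
$$\widehat\varphi(h)=\mathrm Np^{-n/2}\sum_x\varphi(x)\psi(x\cdot h)$$
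is homogeneous and **does not depend on the nontrivial additive character $\psi$**. If $\varphi(0)=0$ and $h\ne0$ defines the hyperplane $\Pi_h$, then
$$\widehat\varphi(h)=\mathrm Np^{-n/2}\Big(\mathrm Np\sum_{x\in\Pi_h(\mathbb F_p)}\varphi(x)-\sum_{x\in\mathbb P^{n-1}(\mathbb F_p)}\varphi(x)\Big).\tag{2.1}$$

Call $f_p$ *admissible* if it is homogeneous, $f_p(0)=\widehat f_p(0)=0$, and $\sum_x|f_p(x)|^2\le \mathrm Np^n$. Then $f_p^*:=\widehat f_p$ is admissible and $f_p^{**}=f_p$. Put
$$u_p(h)=\mathrm Np^{-n}\sum_x|f_p(x)|^2\psi(x\cdot h),\qquad u_p^*(x)=\mathrm Np^{-n}\sum_h|f^*_p(h)|^2\psi(x\cdot h).$$
Both functions are bounded by $1$.

## 3. The mean value estimate

Let $\mathcal P_1,\dots,\mathcal P_r$ be disjoint nonempty finite sets of usable primes, each with $\sum_{p\in\mathcal P_i}\langle p\rangle^{-1}\le C_0$, where $C_0\ge1$. Put $P_i=\max_{p\in\mathcal P_i}\langle p\rangle$. Let an admissible $f_p$ be given for each of these primes.

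For $I\subset[r]=\{1,\dots,r\}$, let $\mathcal Q_I$ be the set of products $\prod_{i\in I}p_i$ with $p_i\in\mathcal P_i$. For $Q\ge1$ a power of two and coefficients $|a_p|\le1$, put
$$S_{I,Q}(x;a)=\sum_{q\in\mathcal Q_I,\ \langle q\rangle=Q}a_qf_q(x).$$
Define $S^*_{I,Q}$ in the same way from the $f_p^*$. We omit $a$ when all $a_p=1$. These sums have $O(2^rQ)$ terms.

Let $B_0\ge2$, $\Lambda\ge1$ and $\lambda_1,\dots,\lambda_r>0$. Let $\alpha,\alpha^*,\beta,\beta^*\in[1,n-1]$, with
$$\alpha+\alpha^*=n.$$
Let $Z,Z^*\subset\mathcal O^n$ be exceptional sets containing $0$. Consider two hypotheses.

**(A)** For each $i$ and each $x\in\mathcal O^n\setminus Z$ with $\|x\|\le B_0$,
$$\sum_{p\in\mathcal P_i}\left(\frac{|f_p(x)|^2}{\langle p\rangle^{\alpha}}+\frac{|u_p^*(x)|}{\langle p\rangle}\right)\le\lambda_i .$$

**(B)** We have $|f_p(x)|^2\le C_0\langle p\rangle^{\beta-1}$ for all $x\in Z$ and all $p$. Also $\#\{x\in Z:\|x\|\le B\}\le\Lambda B^{n-\beta}$ for $1\le B\le B_0$.

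Let (A\*) and (B\*) be the same statements with starred and unstarred objects interchanged. For $J\subset[r]$ write $\lambda_J=\prod_{i\in J}\lambda_i$, and similarly $\kappa_J$ below.

**Proposition 4.** *Assume* (A), (B), (A\*) *and* (B\*). *There is a constant $C_1=C_1(K,n,C_0)$ such that, with*
$$\kappa_i=C_1^r\Lambda(\log B_0)\lambda_i,\qquad \Theta=\max_{1\le i\le r}\ \max_{[i]\subset J\subset[r]}P_i^{\,n}\kappa_J,$$
*we have, for all $Q\le B\le B_0$,*
$$\sum_{x\notin Z,\ \|x\|\le B}|S_{[r],Q}(x)|^2\ll_{K,n}\Theta\,QB^n .$$

*Proof.* Below, $C$ denotes constants depending only on $K,n,C_0$. Let $M_I$ be the least number such that
$$\sum_{x\notin Z,\ \|x\|\le B}|S_{I,Q}(x;a)|^2\le M_I\,QB^n\big(1+(Q/B)^\alpha\big)\tag{3.1}$$
for all $Q$, all $a$ and all $1\le B\le B_0$. Define $M_I^*$ symmetrically, and put $\overline M_I=\max(M_I,M_I^*)$. These numbers are finite, and $\overline M_\emptyset\ll1$.

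**Step 1: Poisson summation.** We claim that for $Q\le B\le B_0$,
$$\sum_{\|x\|\le B}|S_{I,Q}(x;a)|^2\le\mathcal L\,QB^n\Big(1+(Q/B)^\alpha\max_{J\subset I}\lambda_JM^*_{I\setminus J}\Big),\tag{3.2}$$
where $\mathcal L=C^r\Lambda\log B_0\geq 2$.

Fix a Schwartz function $W\ge0$ on $(K\otimes\mathbb R)^n$ that is radial at each infinite place and satisfies $W(x)\ge1$ for $\|x\|\le1$. Choose it so that its Fourier transform $\widehat W$, for the trace pairing, has compact support. Put $T^k=C_2^rB$, with $C_2$ a large constant. The left side of (3.2) is at most
$$\sum_{x\in\mathcal O^n}W(x/T)|S_{I,Q}(x;a)|^2 .$$

Expand the square and write the two moduli as $gq$ and $gq'$. Here $g\in\mathcal Q_J$ for some $J\subset I$, and $q,q'\in\mathcal Q_{I\setminus J}$ are coprime. Fix $J$ and $R=\langle g\rangle$. There are $O(2^r\log B_0)$ choices. Put
$$Q'=Q/R,\qquad B'=Q^2/(RB),\qquad\mathfrak m=gqq'.$$
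Thus $\langle q\rangle=\langle q'\rangle=Q'$ and $\langle\mathfrak m\rangle=Q^2/R$.

For $\varphi=|f_g|^2f_q\overline{f_{q'}}$, Poisson summation gives
$$\sum_xW(x/T)\varphi(x)=c_KT^{kn}\sum_{\xi\in((\mathfrak{md})^{-1})^n}\widehat W(T\xi)\,\frac1{\mathrm N\mathfrak m^{n}}\sum_{y\bmod\mathfrak m}\varphi(y)e(\operatorname{Tr}y\cdot\xi).$$
Substitute $h=D\varpi_{\mathfrak m}\xi$. Then $h$ runs over $(D\mathfrak d^{-1}\mathfrak c^{2|I|-|J|})^n$, a sublattice of $\mathcal O^n$ independent of $g,q,q'$. If $C_2$ is large enough, the support of $\widehat W$ forces $\|h\|\le B'$.

For $p\mid\mathfrak m$, choose $e_p\in D\varpi_{\mathfrak m}p^{-1}$ with $e_p\equiv1\pmod p$. Then $t\mapsto e(\operatorname{Tr}(e_pt/D\varpi_{\mathfrak m}))$ is a nontrivial character of $\mathbb F_p$. The Chinese remainder theorem factors the average over $y$ into local Fourier transforms for these characters. By homogeneity the choice of character is irrelevant, so the average equals
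$$u_g(h)\,(\mathrm Nq\,\mathrm Nq')^{-n/2}f_q^*(h)\overline{f^*_{q'}(h)}.\tag{3.3}$$
At $h=0$ this vanishes unless $J=I$. So the terms with $h=0$ contribute at most $C^rQB^n$ in total.

For $h\ne0$ we separate the variables $g,q,q'$. The weight $\widehat W(Th/D\varpi_{\mathfrak m})$ depends on $\mathfrak m$ only through the vector
$$z_{\mathfrak m}=\big(\log|\sigma_v\varpi_{\mathfrak m}|-k^{-1}\log\langle\mathfrak m\rangle\big)_{v\mid\infty}=\sum_{p\mid\mathfrak m}z_p=O(r).$$
Since $\widehat W$ is smooth and compactly supported, the derivatives of the weight with respect to this vector are bounded uniformly in $h$. After a smooth cutoff, Fourier inversion expresses the weight as
$$\int\omega_h(t)\prod_{p\mid\mathfrak m}e(t\cdot z_p)\,dt,\qquad|\omega_h(t)|\ll r^k(1+|t|)^{-k-1}.$$
Next, if $\mathcal A$ is a uniformly random subset of $\bigcup_i\mathcal P_i$, then
$$1_{(q,q')=1}=4^{|I\setminus J|}\ \mathbb E\prod_{p\mid q}1_{p\in\mathcal A}\prod_{p\mid q'}1_{p\notin\mathcal A}.$$

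For primes dividing $q$ or $q'$, absorb these indicators, the factors $e(t\cdot z_p)$ and the factors $(\langle p\rangle/\mathrm Np)^{n/2}$ into the coefficients. The sum over $q,q'$ becomes a product of two sums $S^*_{I\setminus J,Q'}$, one conjugated, whose coefficients do not depend on $g$ or $h$. By Cauchy–Schwarz, the terms with $h\ne0$ and the given $J,R$ contribute at most
$$C^r\frac{B^n}{Q'^n}\ \sup_{a'}\sum_{0<\|h\|\le B'}\Big(\sum_{g\in\mathcal Q_J,\ \langle g\rangle=R}|u_g(h)|\Big)\,|S^*_{I\setminus J,Q'}(h;a')|^2.\tag{3.4}$$

We may assume $B'\ge1$. Note that $B'\le B_0$ and $Q'/B'=B/Q\ge1$. For $h\notin Z^*$, the sum over $g$ is at most $R\lambda_J$, by (A\*). So these $h$ contribute at most
$$C^r\frac{B^n}{Q'^n}\,R\lambda_J\,M^*_{I\setminus J}\,Q'B'^n(B/Q)^{\alpha^*}=C^rQB^n(Q/B)^\alpha\lambda_JM^*_{I\setminus J}.$$
For $h\in Z^*$, the sum over $g$ is $O(2^rR)$, and (B\*) gives $|S^*_{I\setminus J,Q'}|^2\le C^rQ'^{\,1+\beta^*}$. So these $h$ contribute at most
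$$C^r\frac{B^n}{Q'^n}\,R\,Q'^{\,1+\beta^*}\Lambda B'^{\,n-\beta^*}=C^r\Lambda QB^n(Q/B)^{n-\beta^*}\le C^r\Lambda QB^n.$$
Summing over $J$ and $R$ proves (3.2).

**Step 2: removing a prime.** Let $i\in I$ and $I'=I\setminus\{i\}$, and put $\mu=\max_{J\subset I'}\lambda_J\overline M_{I'\setminus J}$. For every $Q$ and $1\le B\le B_0$,
$$\sum_{x\notin Z,\ \|x\|\le B}|S_{I',Q}(x;a)|^2\le\mathcal L\,QB^n\big(1+(Q/B)^\alpha\mu\big).\tag{3.5}$$
This follows from (3.2) if $Q\le B$, and from (3.1) if $Q>B$.

We have $S_{I,Q}=\sum_{p\in\mathcal P_i}a_pf_pS_{I',Q/\langle p\rangle}$, where terms with $\langle p\rangle>Q$ are zero. For $x\notin Z$ with $\|x\|\le B_0$, Cauchy–Schwarz and (A) give
$$|S_{I,Q}(x;a)|^2\le\lambda_i\sum_{p\in\mathcal P_i}\langle p\rangle^\alpha|S_{I',Q/\langle p\rangle}(x;a)|^2 .$$
By (3.5), the left side of (3.1) is therefore at most
$$\lambda_i\mathcal L\,QB^n\sum_{p\in\mathcal P_i}\frac{\langle p\rangle^\alpha+(Q/B)^\alpha\mu}{\langle p\rangle}.$$
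Hence $M_I\le C_0\mathcal L\lambda_i(P_i^n+\mu)$. By symmetry the same bound holds for $M_I^*$. Choose $C_1$ so that $\kappa_j\ge2C_0\mathcal L\lambda_j$ for all $j$. Then
$$\overline M_I\le\max\Big(\kappa_iP_i^n,\ \max_{i\in J\subset I}\kappa_J\overline M_{I\setminus J}\Big).\tag{3.6}$$

**Step 3: induction.** We claim that $\kappa_{[r]\setminus I}\overline M_I\le\Theta\max(1,\overline M_\emptyset)$ for all $I$. For $I=\emptyset$ this holds because $\kappa_{[r]}\le\Theta$.

Otherwise take $i=\min I$ in (3.6) and multiply by $\kappa_{[r]\setminus I}$. The first term is then at most $\Theta$, since $([r]\setminus I)\cup\{i\}\supset[i]$. The others are bounded by induction on $|I|$. The case $I=[r]$ is the proposition. ∎

## 4. Proofs of Theorem 2 and Corollary 3(b)

*Proof of Theorem 2.* We may assume $B$ is large. Restricting to one ideal class and discarding $O(1)$ primes, we may assume that all $p\in\mathcal P$ are usable. Split $\mathcal P$ into $r$ sets $\mathcal P_i$, each of size $\gg P/\log P$.

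Put $\nu=n-1-s$, and let $\delta_p$ be the density of $A_p$. Covering projective space by a pencil of hyperplanes shows that $\delta_p\ll \mathrm Np^{-\nu}$. For a small constant $c_1>0$, the function
$$f_p(x)=c_1\mathrm Np^{\nu/2}\big(1_{A_p}([x])-\delta_p\big)\quad(x\ne0),\qquad f_p(0)=0,$$
is therefore admissible. By (2.1) and the hyperplane condition,
$$|f_p|^2\ll P^{n-s-1},\qquad|f_p^*|^2\ll P^{2-n+\nu+2(s-1)}=P^{s-1}.$$

Apply Proposition 4 with
$$\alpha=n-s,\quad\alpha^*=s,\quad Z=Z^*=\{0\},\quad\Lambda=1,\quad\lambda_i\ll1,\quad Q=P^r\asymp B.$$
Take the box length to be a large constant multiple of $B$. Then $\Theta\ll P^n(\log B)^r$.

Each point being counted has a representative $x$ in this box. We have $f_p(x)\gg P^{\nu/2}$, except at the $O(\log B)$ primes where $x\equiv0$ and so $f_p(x)=0$. Hence
$$S_{[r],Q}(x)=\prod_{i=1}^r\sum_{p\in\mathcal P_i}f_p(x)\gg Q^{1+\nu/2}(\log B)^{-r}.$$
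The number of points is thus $\ll P^nB^nQ^{-1-\nu}(\log B)^{3r}\ll B^{s+(n+1)/r}$. ∎

*Proof of Corollary 3(b).* By the standard birational projection of bounded height ([BHS, §3]; [PaS] over number fields), we may assume that $X\subset\mathbb P^{n-1}$ is a hypersurface $F=0$ of degree $d$, with $n=m+2$.

If $F$ is not absolutely irreducible, its $K$-points lie on all its conjugate factors, and there are $O(B^{n-2})$ of height at most $B$. The same bound holds if the points of height at most $B$ satisfy a second form of degree $d$ not proportional to $F$.

Otherwise Cramer's rule lets us scale $F$ to have coefficients in $\mathcal O$ of size $B^{O(1)}$, as in [HB3]. Noether's forms [Sch, Ch. V, Thm. 2A] then show, as in [W, §2], that $F$ is absolutely irreducible modulo all but $O(\log B)$ primes. At the remaining primes $F$ does not vanish identically on any hyperplane, so its zero set meets each hyperplane in $O(\mathrm Np^{n-3})$ points. Apply Theorem 2 with $s=n-2$ and $r>(n+1)/\varepsilon$. ∎

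## 5. Frobenius functions of a cover

To replace $B^\varepsilon$ by a power of a logarithm, we need $\lambda_i$ to be a negative power of $P_i$. This will come from Bertini's theorem.

Type I sets satisfy Theorem 1 trivially. So fix a cover $\pi:Y\to\mathbb P^{n-1}$ of degree $d\ge2$. Constants may now depend on $\pi$. Let $B$ be large, put $L=\log B$, and let
$$\mathcal S=\{x\in\mathcal O^n\setminus\{0\}:\ \|x\|\le B,\ [x]\in\pi(Y(K))\}.$$
It suffices to prove $\#\mathcal S\ll B^{n-1}L^{O(1)}$. We may discard vectors on any fixed hypersurface.

We use the classical bound for curves [Se, §9.7]. A fixed irreducible projective curve of degree at least two has $O(H)$ $K$-points of height at most $H$. The same holds for the image of the $K$-points under a fixed cover $C\to\mathbb P^1$ of degree at least two. Such sets have $O(H\log2H)$ integral representatives of size at most $H$.

### Reduction

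Let $t=(l_1:l_2)$ be a pencil of hyperplanes defined over $K$, with integral linear forms $l_1,l_2$. Suppose that the generic fibre of $t\circ\pi$ is not geometrically irreducible. Then $t\circ\pi$ factors rationally through a cover $C\to\mathbb P^1$ of degree at least two. Away from a hypersurface, there are thus $O(BL)$ possible pairs $(l_1(x),l_2(x))$, and $\#\mathcal S\ll B^{n-1}L$.

This includes the case $n=2$. From now on assume $n\ge3$ and

$(*)$ *for every pencil $t$ over $K$, the generic fibre of $t\circ\pi$ is geometrically irreducible.*

### The Galois closure

Choose $U=\{\Delta\ne0\}$, with $\Delta$ a form over $\mathcal O$, above which $\pi$ is finite étale. Choose a finite Galois extension $K'/K$, containing the Hilbert class field, over which the Galois closure $V\to U_{K'}$ is geometrically integral. Let $\Gamma\subset S_d$ be its group. Spread these data out over the integers of $K'$ with finitely many primes inverted.

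Let $\mathcal P$ be the set of primes of $K$ that split completely in $K'$, with finitely many removed as needed. They are principal, hence usable with $\mathfrak c=\mathcal O$. For large $j$,
$$\#\{p\in\mathcal P:\langle p\rangle=2^j\}\asymp2^j/j.\tag{5.1}$$
Choose a prime of $K'$ above each $p\in\mathcal P$. Each $x\in U(\mathbb F_p)$ then has a Frobenius class $\mathrm{Fr}_p(x)\subset\Gamma$.

Throughout, $\chi$ denotes a nontrivial irreducible character of $\Gamma$. Let $\Gamma'$ be a normal subgroup of $\Gamma$. Call a linear subspace $\Pi$ *$\Gamma'$-good* if it meets $U$ and $\Gamma'$ stabilizes every geometric component of $V_\Pi=V|_{\Pi\cap U}$. Call it *$\chi$-good* if it is $\Gamma'$-good for some normal $\Gamma'\not\subset\ker\chi$.

Being $\Gamma'$-good means that $V_\Pi$ and $V_\Pi/\Gamma'$ have the same nonzero number of geometric components. Both notions are therefore constructible on the spread-out Grassmannian [EGA, 9.7.9]. In particular, a polynomial that vanishes on the bad subspaces in characteristic zero also vanishes on them modulo all but finitely many primes.

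If $\Pi$ is a $\chi$-good subspace over $\mathbb F_p$ of dimension $j\ge1$, then, uniformly in $p$ and $\Pi$,
$$\sum_{x\in(\Pi\cap U)(\mathbb F_p)}\chi(\mathrm{Fr}_p(x))\ll \mathrm Np^{\,j-1/2}.\tag{5.2}$$
This is the Lang–Weil form of Chebotarev's theorem, applied to a bounded family of covers. Its main term is $\mathrm Np^j$ times the average of $\chi$ over a coset of the stabilizer of a geometric component. That average vanishes: the stabilizer contains $\Gamma'$, and the $\Gamma'$-invariants form a proper subrepresentation of an irreducible representation.

Extend $\chi(\mathrm{Fr}_p(x))$ by zero to $\mathbb P^{n-1}(\mathbb F_p)$, subtract its mean, and divide by $2|\Gamma|$. Call the result $f_{p,\chi}$, and set $f_{p,\chi}(0)=0$. It is admissible and bounded by $1$. By (5.2), the mean that we subtracted is $O(\mathrm Np^{-1/2})$. By (2.1),
$$|f^*_{p,\chi}(h)|^2\ll \mathrm Np^{n-2}\ \text{ for all }h,\qquad u_{p,\chi}(h)\ll \mathrm Np^{-1}\ \text{ for }h\not\equiv0\pmod p.\tag{5.3}$$

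**Lemma 5.** *There is a set $Z\subset\mathcal O^n$, contained in a fixed hypersurface and containing $0$ and the zeros of $\Delta$, with the following property. If $x\notin Z$ and $\|x\|\le B$, then $u^*_{p,\chi}(x)\ll \mathrm Np^{-1/2}$ for all $\chi$ and all but $O(L)$ primes $p\in\mathcal P$.*

*Proof.* By Bertini's theorem, a general line is $\Gamma$-good. So there is a nonzero polynomial $\Psi(x,y)$ over $\mathcal O_{K'}$ such that, for almost all $p$, the condition $\Psi(x,y)\not\equiv0$ implies that $x,y$ span a $\Gamma$-good line modulo $p$.

Let $Z$ consist of $0$, the zeros of $\Delta$, and the $x$ for which $\Psi(x,\cdot)$ is the zero polynomial. For $x\notin Z$ with $\|x\|\le B$, this polynomial is nonzero modulo all but $O(L)$ primes.

Fix such a prime and write $f=f_{p,\chi}$. Fourier inversion and the homogeneity of $u^*_{p,\chi}$ give
$$u^*_{p,\chi}(x)=\mathrm Np^{-n}\sum_yf(y)\,\frac1{\mathrm Np-1}\sum_{t\in\mathbb F_p^\times}\overline{f(y+tx)}.$$
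When $\Psi(x,y)\not\equiv0$, the inner average is $O(\mathrm Np^{-1/2})$ by (5.2). The remaining $y$ have density $O(1/\mathrm Np)$. ∎

Let $Z_\chi$ be the Zariski closure, in the dual projective space over $\overline K$, of the set of hyperplanes that are not $\chi$-good.

We use a theorem of Poonen and Slavov [PoS]. Let $\phi$ be a morphism from a geometrically irreducible variety to projective space whose nonempty fibres all have the same dimension. Then the hyperplanes whose preimage is not geometrically irreducible form a locus of dimension at most $1+\operatorname{codim}(\operatorname{im}\phi)$. Applied to $V\to\mathbb P^{n-1}$, this gives
$$\dim Z_\chi\le1 .$$
Call $\chi$ *special* if $Z_\chi$ contains a line defined over $K$.

Let $Z^*\subset\mathcal O^n$ consist of $0$ and all representatives of $K$-points on the $Z_\chi$ with $\chi$ not special. A line not defined over $K$ has at most one $K$-point. The bound for curves therefore gives
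$$\#\{h\in Z^*:\|h\|\le H\}\ll H\log2H\qquad(H\ge1).\tag{5.4}$$

**Lemma 6.** *If $\chi$ is not special, $h\notin Z^*$ and $\|h\|\le B$, then $|f^*_{p,\chi}(h)|^2\ll \mathrm Np^{n-3}$ for all but $O(L)$ primes $p\in\mathcal P$.*

*Proof.* One of a fixed finite set of equations for $Z_\chi$ is nonzero at $h$. It stays nonzero modulo all but $O(L)$ primes, and for those primes $\Pi_h$ is $\chi$-good. Now (2.1) and (5.2) give $f^*_{p,\chi}(h)\ll \mathrm Np^{1-n/2}\,\mathrm Np^{n-5/2}$. ∎

## 6. Bias and special characters

A *test set* is a set $\mathcal T\subset\mathcal P$ such that, for some $P$ with $L^{100}\le P\le B^{0.01}$,
$$P\le\langle p\rangle\le P^{1.01}\quad(p\in\mathcal T),\qquad w(\mathcal T):=\sum_{p\in\mathcal T}\langle p\rangle^{-1}\gg1/L .$$
Define the bias of $x$ by
$$b_\chi(x;\mathcal T)=\frac1{w(\mathcal T)}\sum_{p\in\mathcal T}\frac{f_{p,\chi}(x)}{\langle p\rangle},$$
and put $\delta=1/(4|\Gamma|^2)$. Any $O(L)$ primes contribute $o(1)$ to this average.

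**Lemma 7.** *For every $x\in\mathcal S\setminus Z$ and every test set $\mathcal T$, some $\chi$ satisfies $|b_\chi(x;\mathcal T)|\ge\delta$.*

*Proof.* By Jordan's theorem, the transitive group $\Gamma\subset S_d$ has an element $g_0$ without fixed points. If $p\nmid\Delta(x)$, then $\mathrm{Fr}_p(x)$ has a fixed point, because a $K$-point above $[x]$ reduces modulo $p$. Orthogonality of characters then gives
$$\sum_{\chi\ne1}\overline{\chi(g_0)}\,\chi(\mathrm{Fr}_p(x))=-1.$$
Hence $\sum_{\chi\neq 1}\overline{\chi(g_0)}\,b_\chi(x;\mathcal T)=-1/(2|\Gamma|)+o(1)$. Since $\sum_\chi|\chi(g_0)|\le|\Gamma|$, the lemma follows. ∎

To dispose of special characters we need a known bound of Bombieri–Pila type. We include its proof, by Heath-Brown's $p$-adic method [HB3].

**Lemma 8.** *Let $F\in\mathcal O[z,y]$ be irreducible over $K$ and monic of degree $d$ in $y$, with total degree $O(1)$ and coefficients of size $B^{O(1)}$. Then $F=0$ has $O_\varepsilon(B^{1/d+\varepsilon})$ solutions with $z\in\mathcal O$, $\|z\|\le B$ and $y\in K$.*

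*Proof.* Every such $y$ is integral, with $\|y\|\le B^{O(1)}$. Only $O(1)$ solutions have $F_y=0$. Put $P=B^{1/d+\varepsilon}$. A nonzero value of $F_y$ at a solution has $O_\varepsilon(1)$ prime factors of norm at least $P$. So there are $O_\varepsilon(1)$ primes with norm in $[P,2P]$ such that each remaining solution has $F_y\not\equiv0$ modulo one of them.

Fix such a prime $p$, and one of the $O(P)$ solutions $(z_0,y_0)$ modulo $p$ with $F_y\not\equiv0$. In this residue class, Hensel's lemma expresses $y$ as a $p$-adically integral power series in $z-z_0$.

Evaluate the $dm$ monomials $z^iy^j$, with $i<m$ and $j<d$, at any $dm$ solutions in the class. The determinant is divisible by $p^{dm(dm-1)/2}$, and its norm is $\ll_mB^{dm^2/2+O(m)}$. It therefore vanishes if $m$ is large in terms of $\varepsilon$ and $B$ is large.

So all solutions in the class satisfy a nonzero polynomial of bounded degree whose degree in $y$ is less than $d$. By Bézout's theorem there are $O_\varepsilon(1)$ of them. ∎

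**Lemma 9.** *If $\chi$ is special and $\mathcal T$ is a test set, then*
$$\#\{x\in\mathcal S:|b_\chi(x;\mathcal T)|\ge\delta\}\ll B^{n-1}.$$

*Proof.* **The character factors through a pencil.** Let $t$ be the pencil given by a $K$-line in $Z_\chi$. This line is a component of $Z_\chi$, so its general member is not $\chi$-good.

Let $K'(C)$ be the algebraic closure of $K'(t)$ in $K'(V)$. The group $\Gamma$ acts on it with fixed field $K'(t)$. Let $\Gamma'$ be the kernel of this action. The generic fibre of $V\dashrightarrow C$ is geometrically irreducible and stable under $\Gamma'$, so the general member of the pencil is $\Gamma'$-good. It follows that $\Gamma'\subset\ker\chi$.

Thus $\chi$ is a nontrivial irreducible character of the group $\Gamma/\Gamma'$ of the geometrically integral cover $C\to\mathbb P^1$. Apply (5.2) to that cover. We obtain bounded mean-zero functions $\varphi_p$ on $\mathbb P^1(\mathbb F_p)$ such that, away from the reduction of a fixed hypersurface,
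$$f_{p,\chi}(x)=\varphi_p(t(x))+O(\mathrm Np^{-1/2}).\tag{6.1}$$
Moreover $d\ge3$. Indeed, if $d=2$ then $V$ is birational to $Y_{K'}$, and $C$ would contradict $(*)$.

**Choice of coordinates.** By $(*)$ and Bertini's theorem, a general line in a general member of the pencil has geometrically irreducible preimage in $\pi^{-1}(U)$. Such a line meets the base locus of the pencil. Hence, for a general $K$-point of the base locus, the general line through that point has the same property. Choose coordinates so that this point is $(0:\dots:0:1)$ and $t=(x_1:x_2)$. This changes $B$ by a constant factor.

Choose a birational equation $F(x_1,\dots,x_n,y)=0$ for the pullback of $Y$ to $\mathbb A^n\setminus\{0\}$, over $\mathcal O$ and monic of degree $d$ in $y$. For $(x_1,\dots,x_{n-1})$ off a fixed hypersurface, it is irreducible as a polynomial in $x_n,y$. After discarding $O(B^{n-1})$ vectors, Lemma 8 shows that each $(x_1,\dots,x_{n-1})$ extends to $O(B^{0.35})$ elements of $\mathcal S$.

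**Counting biased pairs.** Away from a fixed hypersurface, (6.1) shows that a vector counted in the lemma satisfies
$$\Big|\sum_{p\in\mathcal T}\frac{\varphi_p(x_1,x_2)}{\langle p\rangle}\Big|\ge\frac\delta2\,w(\mathcal T),\tag{6.2}$$
where we set $\varphi_p(0,0)=0$.

Put $j=\lfloor0.45L/\log P\rfloor$. A product of at most $2j$ primes of $\mathcal T$ has norm at most $B^{0.95}$. Weight $\mathcal O^2$ by $W(\cdot/B^{1/k})$, with $W$ as in Section 3 but in two variables. By Poisson summation, this weight is exactly equidistributed modulo every such product.

The normalized $2j$-th moment of the sum in (6.2) therefore equals that of a sum of independent bounded mean-zero variables. By the Marcinkiewicz–Zygmund inequality it is at most $(Cj\,w(\mathcal T)/P)^j$. So the number of pairs of size at most $B$ satisfying (6.2) is
$$\ll B^2(C'L^2/P)^j\le B^2P^{-0.9j}\le B^{1.61}.$$
Together with the previous step, this leaves $O(B^{1.61}B^{n-3}B^{0.35})=O(B^{n-1})$ vectors. ∎

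## 7. Proof of Theorem 1

**The blocks.** Put $\eta=1/(1000n)$, and let $A\ge100$ be a constant to be chosen. Define
$$\ell_1=A\log_2L,\qquad\ell_{i+1}=(1+\eta)\ell_i,\qquad s_i=\ell_1+\dots+\ell_i,\qquad s_0=0.$$
Then $\ell_i=\ell_1+\eta s_{i-1}$. Put $b=\lfloor\log_2B\rfloor$, and let $r$ be maximal such that
$$(1+\eta)s_{r-1}+\ell_r\le b.$$
For large $B$ we have $2\le r\ll\log L$, with an implied constant independent of $A$. Set
$$\mathcal P_i=\{p\in\mathcal P:2^{\ell_i}\le\langle p\rangle<2^{\ell_{i+1}}\}\qquad(i<r),$$
$$\mathcal D_\ell=\{p\in\mathcal P:\langle p\rangle=2^\ell\}\qquad(\ell\in\mathbb Z,\ \ell_r\le\ell\le4\ell_r).$$
By (5.1), $w(\mathcal P_i)\asymp1$ and $w(\mathcal D_\ell)\asymp1/\ell$. Since $4\ell_r\le4\ell_1+4\eta b$, all of these are test sets, and there are $O(L)$ of them.

Remove from $\mathcal S$ the vectors in $Z$. Also remove those with $|b_\chi(x;\mathcal T)|\ge\delta$ for some special $\chi$ and one of these test sets $\mathcal T$. By Lemma 9 we have removed $O(B^{n-1}L)$ vectors.

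**A lower bound at each remaining vector.** Let $x$ remain. By Lemma 7 there are nonspecial $\chi_1,\dots,\chi_{r-1}$ with $|b_{\chi_i}(x;\mathcal P_i)|\ge\delta$. Put $f_p=f_{p,\chi_i}$ for $p\in\mathcal P_i$. Then
$$\Big|\sum_j2^{-j}S_{[r-1],2^j}(x)\Big|=\prod_{i<r}\Big|\sum_{p\in\mathcal P_i}\frac{f_p(x)}{\langle p\rangle}\Big|\ge L^{-O(1)}.$$
Only integers $j$ with $s_{r-1}\le j\le(1+\eta)s_{r-1}$ occur. For one of them, $|S_{[r-1],2^j}(x)|\ge2^jL^{-O(1)}$.

Put $\ell=b-j$. The choice of $r$ gives $\ell\ge\ell_r$, and its maximality gives
$$\ell<(1+\eta)s_r+\ell_{r+1}-s_{r-1}=\eta s_{r-1}+2(1+\eta)\ell_r\le4\ell_r .$$
Take $\mathcal P_r=\mathcal D_\ell$. Choose a nonspecial $\chi_r$ with $|b_{\chi_r}(x;\mathcal P_r)|\ge\delta$, and put $f_p=f_{p,\chi_r}$ for $p\in\mathcal P_r$. With $Q=2^b$ we obtain
$$|S_{[r],Q}(x)|=|S_{[r-1],2^j}(x)|\ \Big|\sum_{p\in\mathcal P_r}f_p(x)\Big|\ge BL^{-O(1)}.\tag{7.1}$$

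There are $O(L|\Gamma|^r)=L^{O(1)}$ possible data $(j,\chi_1,\dots,\chi_r)$. It therefore suffices to count the vectors belonging to one fixed choice.

**The upper bound.** Apply Proposition 4 with $B_0=B$, the sets $Z,Z^*$ of Section 5, and
$$\alpha=\tfrac32,\qquad\alpha^*=n-\tfrac32,\qquad\beta=1,\qquad\beta^*=n-1.$$
We check the four hypotheses.

- (B) holds with $\Lambda\ll 1$, because $|f_p|\le1$ and $Z$ lies on a hypersurface.
- (B\*) holds with $\Lambda\ll L$, by (5.3) and (5.4).
- In (A), Lemma 5 shows that the summand is $O(\langle p\rangle^{-3/2})$ for all but $O(L)$ primes. It is always $O(\langle p\rangle^{-1})$.
- In (A\*), Lemma 6 and (5.3) show that the summand is $O(\langle p\rangle^{-3/2})$ for all but $O(L)$ primes. It is always $O(\langle p\rangle^{-1/2})$.

We may thus take $\Lambda\ll L$ and $\lambda_i\ll L\,2^{-\ell_i/2}$. Since $r\ll\log L$, this gives $\kappa_i\le L^{C_3}2^{-\ell_i/2}$, with $C_3$ independent of $A$. Choose $A\ge4C_3$, so that $\kappa_i\le2^{-\ell_i/4}\le1$.

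Also $P_i\le2^{4\ell_i}$. Hence, whenever $[i]\subset J\subset[r]$,
$$\log_2(P_i^n\kappa_J)\le4n(\ell_1+\eta s_{i-1})-\tfrac14s_i\le4n\ell_1 .$$
So $\Theta\le L^{4nA}$, and Proposition 4 gives
$$\sum_{x\notin Z,\ \|x\|\le B}|S_{[r],Q}(x)|^2\ll B^{n+1}L^{4nA}.$$
By (7.1), the number of vectors with the given data is $\ll B^{n-1}L^{O(1)}$. Hence $\#\mathcal S\ll B^{n-1}L^{O(1)}$, which proves Theorem 1. ∎
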